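\documentclass[10pt,oneside]{amsart}
\usepackage[a4paper,text={140mm,220mm},centering]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cI{\mathcal{I}}
\def\cK{\mathcal{K}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\fs{\mathfrak{s}}
\DeclareMathOperator\Ker{Ker}
\DeclareMathOperator\lk{lk}

\begin{document}

\title[Direct summands in the bipolar filtration]{Direct summands in the bipolar filtration of topologically slice knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The graded quotients $\cT_n/\cT_{n+1}$ of the Cochran--Harvey--Horn bipolar filtration of topologically slice knots are known to have infinite rank. We prove that for every $n\ge 0$ the quotient has a direct summand $\Z^\infty\oplus\Z_2^\infty$. Moreover, this summand lifts to a retract of the whole smooth concordance group, and the retraction kills all $(n+1)$-bipolar knots and all knots with trivial Alexander polynomial. In particular, the group of topologically slice knots modulo Alexander polynomial one knots has such a summand.

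The proof rests on a unique factorization theorem for knots modulo $n$-bipolar knots. It says that the least rank of the correspondence induced by a negative definite self-concordance on the non-cyclotomic part of the Alexander module is a weighted $\ell^1$-norm of concordance homomorphisms. We obtain it from the Fourier expansion of the Ozsv\'ath--Szab\'o $d$-invariants of branched covers. As a further application, we compute the concordance genus on the free part of our summands.
\end{abstract}

\maketitle

\section{Introduction}

By the work of Freedman \cite{Fre} and Donaldson \cite{Don}, the topologically slice knots form a nonzero subgroup $\cT$ of the smooth concordance group $\cC$. A basic problem is to determine $\cT$ as an abelian group, together with its quotient by the subgroup $\Delta$ of knots with trivial Alexander polynomial. Results on this problem come in two strengths. One may find subgroups, which leaves open that they lie in a divisible group, or one may find direct summands, which requires homomorphisms. Endo \cite{Endo} found a subgroup $\Z^\infty$ of $\cT$, and knot Floer homology later gave $\Z^\infty$-summands of $\cT$ and of $\Delta$ \cite{Hom,OSS,KP,DHST}. For torsion, and for the quotient $\cT/\Delta$, the literature provides subgroups: $\cT/\Delta$ contains $\Z^\infty\oplus\Z_2^\infty$ \cite{HLR,HKL}. See the introduction of \cite{KPT} for a recent account.

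To organize $\cT$, Cochran, Harvey, and Horn \cite{CHH} defined the subgroup $\cB_n\subset\cC$ of \emph{$n$-bipolar} knots. These are the knots that are slice both in a positive definite and in a negative definite 4-manifold, with second homology carried by the $n$th derived subgroup of the disk complement (see Definition~\ref{def:negaton}). The groups $\cT_n:=\cT\cap\cB_n$ form the \emph{bipolar filtration}
\[
\cT\supset\cT_0\supset\cT_1\supset\cT_2\supset\cdots .
\]
Cha and M.~H.~Kim \cite{CK} asked what its graded quotients are. The group $\cT_n/\cT_{n+1}$ has infinite rank, even modulo $\Delta$. This is due to Cochran and Horn \cite{CH} for $n=0$, to M.~H.~Kim, S.-G.~Kim, and T.~Kim \cite{KKK} for $n=1$, and to Cha and M.~H.~Kim \cite{CK} and Cha \cite{Cha21} for $n\ge2$. Chen \cite{Chen} found a subgroup $\Z_2^\infty$ for $n=0$.

These arguments do not produce summands. The homomorphisms of \cite{Hom,OSS,DHST} vanish on $\cT_0$. The obstructions that reach further assert that an invariant vanishes, or has a sign, on \emph{some} metabolizer, and such an assertion is not additive. Our first result is that summands nevertheless exist at every level.

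\begin{theorem}\label{thm:graded}
For every $n\ge0$, the group $\cT_n/\cT_{n+1}$ has a direct summand isomorphic to $\Z^\infty\oplus\Z_2^\infty$. So do $\cT_n/(\cT_{n+1}+\cT_n\cap\Delta)$, $\cT$, and $\cT/\Delta$.
\end{theorem}

We are not aware of an earlier nonzero cyclic summand of $\cT/\Delta$, or of $\cT_n/\cT_{n+1}$ for $n\ge1$. Theorem~\ref{thm:graded} is a formal consequence of the following statement, in which $\lambda:=(t-2)(2t-1)$.

\begin{theorem}\label{thm:main}
For every $n\ge0$ there are a subgroup $\cS_n\cong\Z^\infty\oplus\Z_2^\infty$ of $\cT_n$ and a homomorphism $\cC\to\cS_n$ which is the identity on $\cS_n$ and vanishes on $\cB_{n+1}+\Delta$. If $n\ge1$, it also vanishes on every knot whose Alexander polynomial is coprime to $\lambda$.
\end{theorem}

For $n\ge1$, the summand therefore survives in the $\lambda$-primary part of $\cT_n/\cT_{n+1}$, which was shown to have infinite rank in \cite{Cha21,KKK}.

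To prove Theorem~\ref{thm:main}, we turn metabolizer obstructions into homomorphisms. Fix a set $\Omega$ of irreducible elements of $\Lambda:=\Q[t^{\pm1}]$, taken up to units. We assume that $\Omega$ is closed under $t\mapsto t^{-1}$ and that no member of $\Omega$ vanishes at a root of unity. Let $A(K)$ be the sum of the primary components of the rational Alexander module of $K$ which belong to $\Omega$. A negative definite 4-manifold $W$ as in the definition of $\cB_n$ is called an \emph{$n$-negaton}. If $n\ge1$ and $W$ is an $n$-negaton for $K$, then
\[
P(W):=\Ker\{A(K)\to H_1(W;\Lambda)\}
\]
is a metabolizer for the Blanchfield form \cite[Theorem~5.8]{CHH}. An $n$-negaton for $K\#-K$ is a negative definite self-concordance of $K$, and its metabolizer is a correspondence from $A(K)$ to itself. We consider the least rank of such a correspondence:
\[
\|K\|_n:=\min_W\big(\dim_\Q A(K)-2\dim_\Q(P(W)\cap A(K))\big),
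\]
where $W$ runs over the $n$-negatons for $K\#-K$.

\begin{theorem}\label{thm:factor}
Let $n\ge1$. There are groups $G_a$, each equal to $\Z$ or $\Z_2$, positive even integers $w_a$, and a homomorphism $\Phi=(\phi_a)\colon\cC\to\bigoplus_aG_a$ vanishing on $\cB_n$, such that
\[
\|K\|_n=\sum_a w_a\,|\phi_a(K)|
\]
for every knot $K$. Here the nonzero element of $\Z_2$ has absolute value $1$.
\end{theorem}

Theorem~\ref{thm:factor} concerns all knots. The indices $a$ play the role of primes, and $\phi_a(K)$ is the exponent of $a$ in $K$. For example, if $K$ has odd order or is infinitely divisible in $\cC/\cB_n$, then $\|K\|_n=0$. Now let $n\ge1$ and let $\Omega$ contain the factors of $\lambda$. The classes with $\|K\|_{n+1}=0$ form a subgroup of $\cT_n/\cT_{n+1}$, and by the examples of Section~\ref{sec:main} the quotient by this subgroup is exactly $\Z^\infty\oplus\Z_2^\infty$. We do not identify this subgroup, so the isomorphism type of $\cT_n/\cT_{n+1}$ itself remains open.

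The proof of Theorem~\ref{thm:factor} starts from the $d$-invariant inequality for negatons. An averaging argument shows that it becomes an equality after passing to self-concordances of least rank. A Fourier expansion then forces the metabolizer of a connected sum to match the summands in pairs. The use of a congruence with the linking form to force an invariant to be nonzero goes back to Livingston and Naik \cite{LN}. Correction terms were applied to metabolizers of multiples of a knot in \cite{JN}, and were summed over subgroups in \cite{GRS}. To show that our examples have nonzero rank, we combine $d$-invariants and von Neumann $\rho$-invariants following \cite{CHH,CK,Cha21,KKK}.

Theorem~\ref{thm:factor} also bounds the \emph{concordance genus}, the least Seifert genus in a concordance class. The next result sharpens \cite[Theorem~1.4]{KKK}.

\begin{theorem}\label{thm:genus}
For every $n\ge1$ there are knots $K_1,K_2,\ldots$ in $\cT_n$ such that each finite sum $\#_i\,c_iK_i$ has concordance genus $\sum_i|c_i|$.
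\end{theorem}

\begin{proof}
In Section~\ref{sec:main} we apply Theorem~\ref{thm:factor} to $(n+1)$-negatons and find genus one knots $K_i\in\cT_n$ whose images under $\Phi$ generate distinct summands $G_a=\Z$. If $K$ is concordant to $\#_i\,c_iK_i$, then
\[
2g(K)\ge\dim A(K)\ge\|K\|_{n+1}\ge2\sum_i|c_i|.
\]
The connected sum itself attains this bound.
\end{proof}

Section~\ref{sec:factor} contains the proof of Theorem~\ref{thm:factor}. Section~\ref{sec:main} proves Theorem~\ref{thm:main} for $n\ge1$. The case $n=0$ uses a version of Theorem~\ref{thm:factor} for double branched covers and is treated in the Appendix.

Manifolds are smooth and oriented. We write $E(K)$ for the exterior of $K$, $M(K)$ for its zero-framed surgery, $\Sigma_r(K)$ for its $r$-fold cyclic branched cover, $-K$ for its reversed mirror image, and $U$ for the unknot.

\section{Negatons, correction terms and unique factorization}\label{sec:factor}

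\subsection{The bipolar filtration and relations}

Let $G^{(n)}$ denote the $n$th derived subgroup of a group $G$.

\begin{definition}[{\cite[Definition~5.1]{CHH}}]\label{def:negaton}
An \emph{$n$-negaton} for $K$ is a compact connected 4-manifold $W$ with $\partial W=M(K)$ and the following properties.
\begin{enumerate}
\item $H_1(M(K))\to H_1(W)$ is an isomorphism, and a meridian normally generates $\pi_1(W)$.
\item $H_2(W)$ has a basis of disjoint closed connected surfaces of square $-1$ whose fundamental groups map into $\pi_1(W)^{(n)}$.
\end{enumerate}
The knot $K$ is \emph{$n$-negative} if it has an $n$-negaton, \emph{$n$-positive} if $-K$ is $n$-negative, and \emph{$n$-bipolar} if it is both.
\end{definition}

Fix $n\ge1$ and $\Omega$ for the rest of this section. A \emph{metabolizer} is a submodule equal to its orthogonal complement. If $P$ is a metabolizer of an orthogonal sum $\bigoplus A_i$ of nonsingular forms, then an element of $A_i$ is orthogonal to the projection $\mathrm{pr}_i(P)$ exactly when it lies in $P$. Thus
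\begin{equation}\label{eq:proj}
\mathrm{pr}_i(P)=(P\cap A_i)^\perp\subset A_i .
\end{equation}

Let $T=(K_1,\ldots,K_s)$ be a tuple of knots. Let $F$ be a sphere with $s$ holes. Glue each $E(K_i)$ to $F\times S^1$, matching its meridian with $S^1$ and its longitude with a component of $\partial F$. The result $M(T)$ is $M(K_1\#\cdots\#K_s)$. A lift of $F$ to the infinite cyclic cover identifies the Alexander module of $M(T)$ with the sum of those of the $K_i$. Since $E(-K)=-E(K)$ with the same meridian, $A(-K)$ is the module $A(K)$ with the opposite form. We treat $K$ and $-K$ as different symbols even if they are isotopic.

We call $T$ \emph{balanced} if $K_1\#\cdots\#K_s$ is $n$-bipolar. A \emph{relation} on a balanced tuple $T$ is a metabolizer $P(W)\subset\bigoplus A(K_i)$, where $W$ is an $n$-negaton with boundary $M(T)$. Every balanced tuple $T$ carries a relation, and so does $-T:=(-K_1,\ldots,-K_s)$. Diffeomorphisms of $F$ allow us to reorder the entries of a relation.

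\begin{lemma}\label{lem:glue}
\leavevmode
\begin{enumerate}
\item If $P$ and $P'$ are relations on $T$ and $T'$, then the \emph{sum} $P\oplus P'$ is a relation on $(T,T')$.
\item If $P$ is a relation on $(T,J,-J)$, then the \emph{contraction}
\[
\{x\mid(x,y,-y)\in P\text{ for some }y\in A(J)\}
\]
is a relation on $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W$ and $W'$ be $n$-negatons bounded by $M(T,T_0)$ and $M(-T_0,T')$. Their boundaries contain oppositely oriented copies of the exterior $E$ of the connected sum of the entries of $T_0$. This is a homology circle whose group is normally generated by a meridian. By the Mayer--Vietoris and van Kampen theorems, $W\cup_EW'$ is an $n$-negaton bounded by $M(T,T')$. Its Alexander module is the pushout of those of $W$ and $W'$ over that of $E$. Hence its metabolizer is
\[
\{(x,x')\mid(x,u)\in P(W)\text{ and }(-u,x')\in P(W')\text{ for some }u\}.
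\]
For (1), let $T_0$ be empty, so that $E$ is a solid torus. For (2), let $T_0=(J,-J)$ and $W'=E(J)\times[0,1]$, whose metabolizer is $\{(y,-y)\}$.
\end{proof}

To \emph{glue} two relations along entries $J$ and $-J$ means to form their sum and contract these entries.

\subsection{Reduced relations}

For each pair $\{K,-K\}$, fix a relation $e$ on $(K,-K)$ which realizes $\|K\|_n$. Put
\[
I(\pm K):=e\cap A(\pm K),\qquad V(\pm K):=I(\pm K)^\perp/I(\pm K).
\]
By \eqref{eq:proj}, $e$ induces an isomorphism $V(K)\cong V(-K)$. The same holds for any relation on $(K,-K)$, so $e$ also realizes $\|{-K}\|_n$, and $\dim V(\pm K)=\|K\|_n$. We call a relation on $(K_1,\ldots,K_s)$ \emph{reduced} if it contains every $I(K_i)$.

\begin{lemma}\label{lem:reduced}
\leavevmode
\begin{enumerate}
\item Every balanced tuple carries a reduced relation. Sums and contractions of reduced relations are reduced.
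\item If $P$ is reduced, then $P\cap A(K_i)=I(K_i)$ for all $i$.
\item The submodule $I(K)^\perp\cap I(-K)^\perp$ of $A(K)=A(-K)$ maps onto both $V(K)$ and $V(-K)$, with the same kernel.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Glue the chosen relation $e$ to each entry of an arbitrary relation. The result is reduced. The second assertion is immediate.

(2) Glue $P$ to a relation on $-T$ along all entries except $K_i$. This gives a relation on $(K_i,-K_i)$ containing $P\cap A(K_i)$. By the choice of $e$, we have $\dim(P\cap A(K_i))\le\dim I(K_i)$.

(3) Write $I=I(K)$ and $I'=I(-K)$, and let $y\in I\cap I'^\perp$. By \eqref{eq:proj}, $(x,y)\in e$ for some $x$. Since also $(-y,0)\in e$, the relation obtained by gluing two copies of $e$ contains $(x,0)$. By (2), $x\in I$. Hence $(0,y)\in e$, that is, $y\in I'$. By symmetry,
\[
I\cap I'^\perp=I\cap I'=I'\cap I^\perp,
\]
so the two kernels agree. The orthogonal complement of $(I^\perp\cap I'^\perp)+I$ is $(I+I')\cap I^\perp=I+(I'\cap I^\perp)=I$. So the map to $V(K)$ is onto, and likewise for $V(-K)$.
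\end{proof}

We use (3) to identify $V(-K)$ with $V(K)$, equipped with the opposite form. A reduced relation $P$ is the preimage of a metabolizer $\bar P\subset\bigoplus V(K_i)$. By (2) and \eqref{eq:proj},
\begin{equation}\label{eq:noloop}
\bar P\cap V(K_i)=0\quad\text{and}\quad\mathrm{pr}_i(\bar P)=V(K_i).
\end{equation}
Passing from $P$ to $\bar P$ commutes with contraction. Indeed, if $(x,y,-y)\in P$, then $y\in I(J)^\perp\cap I(-J)^\perp$. Conversely, every class in $V(J)$ has a representative in this intersection.

\subsection{Unique factorization}

We first deduce Theorem~\ref{thm:factor} from the following proposition, whose proof occupies Subsection~\ref{sub:d}.

\begin{proposition}\label{prop:match}
Each $V(K)$ is an orthogonal sum of nonzero submodules, called \emph{atoms}, which are the same for $K$ and $-K$ and have the following property. For every reduced relation $P$, the atoms of its entries can be partitioned into pairs so that $\bar P$ is the direct sum of graphs of isomorphisms between paired atoms.
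\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:factor}]
The partition is determined by $\bar P$, and we call it a \emph{matching}. For an atom $a$ of $K$, let $a^*$ be the same atom regarded as an atom of $-K$. When entries $J$ and $-J$ are contracted, the new matching is obtained by identifying each atom $c$ of $J$ with $c^*$, following the resulting paths, and discarding closed cycles. By \eqref{eq:noloop},
\begin{equation}\label{eq:star}
\text{no matching pairs two atoms of the same entry.}
\end{equation}
Two atoms of $K$ are called \emph{separated} if, in some matching having $K$ as an entry, their partners lie in different entries.

\medskip
\noindent\emph{Claim.} If $a$ and $b$ are separated atoms of $K$, there is a matching $m_{a,b}$ on a tuple of copies of $K$ and $-K$ with the following properties. Each atom $c$ of a copy of $K$ is paired with $c^*$ in a copy of $-K$. For some copy of $K$, the partners of $a$ and $b$ lie in different copies of $-K$.
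\medskip

To prove the claim, let $m$ be a matching on $(K,L_1,\ldots,L_k)$ which separates $a$ and $b$, and let $m'$ be any matching on the negative tuple. Gluing along all the $L_i$ gives a matching $m_0$ on $(K,-K)$. By \eqref{eq:star}, it pairs $c$ with $f(c)^*$ for a permutation $f$ of the atoms of $K$.

Let $\Theta$ be the graph with vertices $m,m'$ and one edge for each $L_i$. The path which starts at $c$ traces an edge path $\ell_c$ from $m$ to $m'$ in $\Theta$. By \eqref{eq:star} it never backtracks. The paths $\ell_a$ and $\ell_b$ begin with different edges, so they are not homotopic relative to their ends. Since free groups are residually finite, $\Theta$ has a finite cover in which their lifts from some vertex end at different vertices.

Place a copy of $m$ or $m'$ at each vertex of this cover and glue along its edges. The resulting matching pairs each $c$ with $f(c)^*$ in a copy of $-K$, and it separates $a$ and $b$. Finally, glue a chain of $q-1$ copies of $m_0$ to every copy of $-K$, where $q$ is the order of $f$. This proves the claim.

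Being non-separated is an equivalence relation on the atoms of $K$. We call the sum of the atoms in one class a \emph{molecule}. The matching $m_{a,b}$ also separates $a^*$ and $b^*$, so the molecules of $-K$ are the $\mu^*$, where $\mu$ is a molecule of $K$.

Every matching pairs whole molecules with whole molecules. To see this, let $a$ and $b$ lie in one molecule, with partners $a'$ and $b'$ in an entry $L$. If $a'$ and $b'$ were separated, then gluing along $L$ a matching which separates $a'^*$ and $b'^*$ would separate $a$ and $b$.

For molecules $\mu$ and $\nu$ of any two knots, write $\mu\sim\nu$ if some matching pairs $\mu$ with $\nu^*$. Gluing shows that $\sim$ is transitive. Given a matching $m$ on $T$, choose a matching $m'$ on $-T$, and put $g(\mu)=m(\mu)^*$ and $g'(\nu)=m'(\nu)^*$. Then $g'g$ permutes the finitely many molecules of the entries of $T$, so the chain
\[
\mu\sim g(\mu)\sim g'g(\mu)\sim\cdots
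\]
returns to $\mu$. Hence $\sim$ is symmetric. It is also reflexive, since every molecule occurs in a matching. Moreover $\mu\sim\nu$ implies $\nu^*\sim\mu^*$.

Let $G$ be the abelian group generated by the equivalence classes $[\mu]$, with relations $[\mu]+[\mu^*]=0$. It has one cyclic summand $G_a$ for each set $a=\{[\mu],[\mu^*]\}$. This summand is $\Z_2$ if $\mu\sim\mu^*$ and is $\Z$ otherwise. Put $w_a:=\dim\mu$. This number is even, because the order of the nonsingular module $\mu$ is a symmetric polynomial without roots $\pm1$. Define $\Phi(K):=\sum[\mu]$, the sum over the molecules of $K$.

A matching shows that $\sum\Phi(K_i)=0$ for every balanced tuple. Applying this to tuples with at most three entries, we see that $\Phi$ is a homomorphism on $\cC/\cB_n$.

Since $\|K\|_n$ is the sum of the dimensions of the molecules of $K$, it remains to show that there is no cancellation in $\Phi(K)$. Suppose that $\mu\ne\nu$ are molecules of $K$ with $\mu\sim\nu^*$. Then some matching has two entries equal to $K$, and pairs an atom $a\subset\mu$ of the first with an atom $b\subset\nu$ of the second. The atoms $a$ and $b$ of $K$ are separated. Glue these two entries to the two distinguished copies of $-K$ in $m_{a,b}$. The result pairs $a$ with $b$ in a single copy of $K$, contrary to \eqref{eq:star}.
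\end{proof}

\subsection{Correction terms}\label{sub:d}

Let $r$ be a prime. The group
\[
H_1(\Sigma_r(K))=H_1(M(K);\Z[t^{\pm1}])/(t^r-1)
\]
is finite, and $t-1$ acts invertibly on it. Hence exactly one spin$^c$ structure $\fs_0$ on $\Sigma_r(K)$ is invariant under the deck group. By uniqueness it is self-conjugate, and so comes from a spin structure. For $z\in H_1(\Sigma_r(K))$ with Poincar\'e dual $\hat z$, put
\[
d_K(z):=d(\Sigma_r(K),\fs_0+\hat z).
\]
By \cite{OS}, $d_K$ is an even function, it is additive under connected sum, and $d_{-K}=-d_K$. Moreover $d\equiv(c_1^2-\operatorname{sign})/4\pmod 2$ for any spin$^c$ filling. Using a simply connected spin filling, we obtain
\begin{equation}\label{eq:cong}
d_K(z)-d_K(0)\equiv\lk(z,z)\pmod\Z
\end{equation}
for one of the two sign conventions for the linking form $\lk$, which we adopt.

The next lemma is due to Cochran, Harvey, and Horn \cite[Section~6]{CHH}. We recall the proof because we need to know the metabolizer.

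\begin{lemma}\label{lem:d}
Let $W$ be a $1$-negaton for $K$. Then
\[
P_r(W):=\Ker\{H_1(\Sigma_r(K))\to H_1(W;\Z[t^{\pm1}])/(t^r-1)\}
\]
is a metabolizer for the linking form, and $d_K\ge0$ on $P_r(W)$.
\end{lemma}

\begin{proof}
Let $b=b_2(W)$. Attach a 2-handle to the $r$-fold cyclic cover of $W$ to obtain a manifold $Y$ with $\partial Y=\Sigma_r(K)$. Then $H_1(Y)=H_1(W;\Z[t^{\pm1}])/(t^r-1)$. Multiplication by $t-1$ is onto on this group, and $t^r-1\equiv(t-1)^r\pmod r$. So $H_1(Y)$ is finite, and the Euler characteristic gives $b_2(Y)=rb$.

The $rb$ lifts of the surfaces in $W$ are disjoint and have square $-1$. Hence they form a basis of $H_2(Y)$ modulo torsion. As the intersection form is unimodular, $P_r(W)$ is a metabolizer, and its dual is the image of the torsion subgroup of $H^2(Y)$.

This torsion subgroup acts freely and transitively on the spin$^c$ structures whose $c_1$ evaluates to $1$ on every lifted surface. Since $t-1$ is invertible on it, one of these structures is invariant and so restricts to $\fs_0$. Thus for $z\in P_r(W)$, the structure $\fs_0+\hat z$ extends over $Y$ with $c_1^2=-rb$. Now apply the inequality $c_1^2+b_2(Y)\le4d$ of \cite[Theorem~9.6]{OS}.
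\end{proof}

We pass between rational modules and branched covers as follows. For a submodule $B\subset H_1(M(K);\Lambda)$ and a prime $p$, let $B_{r,p}$ be the image of $B\cap H_1(M(K);\Z[t^{\pm1}])$ in the $p$-primary part of $H_1(\Sigma_r(K))$. The phrase \emph{for large $p$} means: for all primes $r$, and all odd primes $p$ above a bound which depends on the finitely many objects under discussion but not on $r$.

\begin{lemma}\label{lem:red}
\leavevmode
\begin{enumerate}
\item For large $p$, we have $(B+B')_{r,p}=B_{r,p}+B'_{r,p}$ and $(B\cap B')_{r,p}=B_{r,p}\cap B'_{r,p}$.
\item If $B'\subset B\subset A(K)$ and $B'_{r,p}=B_{r,p}$ for large $p$, then $B'=B$.
\item Let $W$ be a $1$-negaton for $K$. For large $p$, the linking form is nonsingular on $A(K)_{r,p}$, and $P(W)_{r,p}$ is a metabolizer of $A(K)_{r,p}$ contained in $P_r(W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) After inverting the leading coefficient of $\Delta_K$, the integral Alexander module becomes a lattice in the rational one. Let $H$ be its localization at $p$, and put $B_{(p)}=B\cap H$. The quotient $H/B_{(p)}$ is torsion-free, so $t^r-1$ is injective on it. Hence $B_{r,p}=B_{(p)}/(t^r-1)$. For large $p$ the sequence
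\[
0\to(B\cap B')_{(p)}\to B_{(p)}\oplus B'_{(p)}\to(B+B')_{(p)}\to0
\]
is exact, and it stays exact modulo $t^r-1$.

(2) Let $g_B\in\Z[t]$ be the primitive order of $B$, and put $N_r(g)=\prod_{\zeta^r=1}|g(\zeta)|$. For large $p$, the order of $B_{r,p}$ is the $p$-part of $N_r(g_B)$. Suppose that $g=g_B/g_{B'}$ is not a unit. It has no root of unity as a root, and $g(1)=\pm1$. The theorem of Riley \cite{Ril} and Gonz\'alez-Acu\~na and Short \cite{GS}, applied to the Alexander polynomial $g(t)g(t^{-1})$, shows that $N_r(g)\to\infty$.

If $p$ divides $N_r(g)$, then $g$ has a root of order exactly $r$ in characteristic $p$. So each $p$ divides $N_r(g)$ for only finitely many primes $r$. Therefore arbitrarily large primes $p$ divide some $N_r(g)$, contrary to the hypothesis.

(3) Let $A'$ be the sum of the primary components not belonging to $\Omega$. The orders of $A(K)$ and $A'$ are symmetric, and they are coprime modulo large $p$. Since $t$ preserves the linking form, $A(K)_{r,p}$ and $A'_{r,p}$ are orthogonal. By (1), the form is nonsingular on each.

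The $\Z$-torsion of $H_1(W;\Z[t^{\pm1}])$ has bounded exponent, so $P(W)_{r,p}\subset P_r(W)$ for large $p$. In particular $P(W)_{r,p}$ is isotropic. The orders of $P(W)$ and $A(K)/P(W)$ are reciprocal polynomials, so $|P(W)_{r,p}|^2=|A(K)_{r,p}|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:match}]
Throughout, $p$ is large. By Lemma~\ref{lem:red}~(1), reduction commutes with all constructions made from sums and intersections, including projections and graphs. Put $V(K)_{r,p}:=(I(K)^\perp)_{r,p}/I(K)_{r,p}$, and reduce submodules of $V(K)$ through their preimages. Applying \eqref{eq:proj} to both $e$ and $e_{r,p}$ gives $(I(K)^\perp)_{r,p}=(I(K)_{r,p})^\perp$. Hence $V(K)_{r,p}$ inherits a nonsingular linking form. For a coset $v\in V(K)_{r,p}$, define
\[
\delta_K(v):=\min\{d_K(z)\mid z\in v\}.
\]

\noindent\emph{Step 1: the inequalities are equalities.} We show that $\delta_{-K}=-\delta_K$, and that for a reduced relation $P$ on $T=(K_1,\ldots,K_s)$,
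\begin{equation}\label{eq:zero}
\sum_i\delta_{K_i}(v_i)=0\quad\text{for all }(v_1,\ldots,v_s)\in\bar P_{r,p}.
\end{equation}
By Lemma~\ref{lem:reduced}~(3), each $v$ has a representative which serves for both $K$ and $-K$. Hence $\delta_K+\delta_{-K}\le0$. Any representatives of the $v_i$ form an element of $P_{r,p}$. So the sum in \eqref{eq:zero} is nonnegative, by Lemmas~\ref{lem:d} and~\ref{lem:red}~(3).

Let $h(K)$ be the mean value of $\delta_K$. By \eqref{eq:noloop}, the mean of the sum over $\bar P_{r,p}$ is $\sum h(K_i)$. Using also a reduced relation on $-T$, we find
\[
0\le\sum_ih(K_i)\le-\sum_ih(-K_i)\le0 .
\]
Thus all the inequalities above are equalities. Every knot is an entry of a balanced tuple, so both assertions follow.

\medskip
\noindent\emph{Step 2: the atoms.} Expand
\[
\delta_K(v)=\sum_{u\in V(K)_{r,p}}c_K(u)\exp\big(2\pi\sqrt{-1}\lk(u,v)\big),
\]
and let $Z(K)$ be the set of $u\ne0$ with $c_K(u)\ne0$. Since $\delta_K$ is real, $Z(K)=-Z(K)$. By Step 1, $Z(-K)=Z(K)$.

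The set $Z(K)$ generates $V(K)_{r,p}$. Indeed, if $v$ is orthogonal to $Z(K)$, then $\delta_K(v'+v)=\delta_K(v')$ for all $v'$. By \eqref{eq:cong}, $2\lk(v,v')+\lk(v,v)=0$ for all $v'$. As $p$ is odd, this gives $v=0$.

Call a finite family of mutually orthogonal submodules $B_j\subset V(K)$ a \emph{splitting} if $Z(K)\subset\bigcup_j(B_j)_{r,p}$ for large $p$. Since $Z(K)$ generates, Lemma~\ref{lem:red}~(2) gives $\sum B_j=V(K)$. The sum is direct because the form is nonsingular. If $\{B_j\}$ and $\{B'_k\}$ are splittings, then so is $\{B_j\cap B'_k\}$. Hence a splitting with the largest number of nonzero members refines every other splitting. Its nonzero members are the atoms.

\medskip
\noindent\emph{Step 3: the pairs.} Let $P$ be reduced, and write $V_i=V(K_i)$ and $Z_i=Z(K_i)$. For $j\ne i$, let $V_{ij}$ be the projection of $\bar P\cap(V_i\oplus V_j)$ to $V_i$. By \eqref{eq:noloop}, this intersection is the graph of an isomorphism $\varphi_{ij}\colon V_{ij}\to V_{ji}$. Since $\bar P$ is isotropic, $\varphi_{ij}$ reverses the form, and $V_{ij}\perp V_{ik}$ for $j\ne k$.

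Regard \eqref{eq:zero} as a linear relation among characters of $\bar P_{r,p}$. As $\bar P_{r,p}$ is a metabolizer, two elements $u,u'$ give the same character exactly when $u-u'\in\bar P_{r,p}$. Let $u\in Z_i$. By \eqref{eq:noloop}, its character is nontrivial and is given by no other element of $(V_i)_{r,p}$. Distinct characters are linearly independent. So there are $j\ne i$ and $u'\in Z_j$ with $u-u'\in\bar P_{r,p}$. In other words,
\[
u\in(V_{ij})_{r,p}\quad\text{and}\quad\varphi_{ij}(u)=-u'\in Z_j .
\]
It follows that $\{V_{ij}\}_{j\ne i}$ is a splitting of $V_i$. In particular $j$ is determined by $u$, and $\varphi_{ij}$ maps $Z_i\cap(V_{ij})_{r,p}$ bijectively to $Z_j\cap(V_{ji})_{r,p}$.

Therefore the images under $\varphi_{ij}$ of the atoms in $V_{ij}$, together with the $V_{jk}$ for $k\ne i,j$, form a splitting of $V_j$. So each image is a sum of atoms. The same holds for $\varphi_{ji}=\varphi_{ij}^{-1}$, and hence $\varphi_{ij}$ maps atoms to atoms. Finally, the graphs of the $\varphi_{ij}$ with $i<j$ are independent and have total dimension $\frac12\sum\dim V_i=\dim\bar P$. Thus their sum is $\bar P$.
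\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

In this section $n\ge1$ and $\Omega=\{t-2,2t-1\}$. We write $S(\eta,J)$ for the result of \emph{infecting} a knot $S$ by $J$ along an unknotted curve $\eta$. Thus a neighborhood of $\eta$ is replaced by $E(J)$, and $\eta$ becomes a meridian of $J$. All our infection curves have linking number zero with $S$, so infection preserves the Alexander module and the Blanchfield form.

Let $D_\pm(C,k)$ be the $k$-twisted Whitehead double of $C$ with clasp of sign $\pm$, and let $D:=D_+(T_{2,3},0)$. Let $R$ be the knot $9_{46}$ with its genus one Seifert surface, as in \cite{CK,KKK}. Let $\alpha$ and $\beta$ be the linking circles of its two bands, called $\alpha_J$ and $\alpha_D$ there, and let $R(J,C)$ be the result of infecting them by $J$ and $C$. The classes of $\alpha$ and $\beta$ generate the two summands of
\[
A(R)=\Lambda/(t-2)\oplus\Lambda/(2t-1).
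\]
Cutting either band of $R$ gives an unlink, so $R(J,U)$ and $R(U,C)$ are slice. We use the following known results.

\begin{enumerate}
\item[(F1)] If $S$ is $n$-negative and $J$ is $(n-1)$-negative, then $S(\eta,J)$ is $n$-negative. The same holds with ``positive''. The knot $D$ is topologically slice and is $k$-positive for all $k$. See \cite[Proposition~3.3 and Corollary~3.7]{CHH} and \cite{Fre}.
\item[(F2)] Call a knot \emph{$\nu^+$-trivial} if $\nu^+(J)=\nu^+(-J)=0$. Such knots are closed under sums, inverses, and infection of slice knots \cite{KP,Sato}. The knots $J_1:=D_-(2T_{2,3},4)$ and $J_2:=D_-(18T_{2,3},36)$ are $0$-negative and $\nu^+$-trivial \cite[Lemma~3.1]{KKK}. From their Seifert matrices, $\sigma_{J_i}(e^{\sqrt{-1}\theta})$ is $0$ for $\cos\theta>c_i$ and $2$ for $\cos\theta<c_i$, where $c_1=\frac78$ and $c_2=\frac{71}{72}$.
\item[(F3)] If $J$ is $\nu^+$-trivial and $H_1(\Sigma_r(S))$ has odd order, then $d_{S(\eta,J)}=d_S$.
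\item[(F4)] If $r$ is an odd prime and $z\in H_1(\Sigma_r(R(U,D)))\cong(\Z_{2^r-1})^2$ is the class of a lift of $\alpha$, then $d_{R(U,D)}(2^{r-1}z)\le-\frac32$ \cite[Theorem~5.4]{CK}.
\end{enumerate}

Fact (F3) follows from \cite[Theorem~1.3]{KKK}. That theorem states that $\Z_2$-homology spheres obtained by the same surgery on the satellite links $P(J)$ and $P(U)$ have the same correction terms when $J$ is $\nu^+$-trivial. The exterior of a framed knot in a closed 3-manifold is always a surgery on a link $P$ in a solid torus. So the theorem applies to the $r$ lifts of $\eta$ one at a time.

\subsection{The knots}

Let $S$ be a genus one knot and $\alpha$ the linking circle of one of its bands. Place $S\#-S$ so that the point reflection $\tau(v)=-v$ of $\R^3\cup\{\infty\}$ exchanges the two summands. Let $\alpha'$ and $\alpha''$ be parallel copies of $\alpha$. Let $\gamma$ be an oriented band sum of $\alpha'$ and $\tau\alpha''$. By general position, the connecting band may be chosen disjoint from its image under $\tau$, from the bands of the Seifert surfaces, and from the interiors of the small disks bounded by their linking circles. Then $\gamma$, $\tau\gamma$, and the linking circles form an unlink.

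If $K$ is obtained from $S$ by tying knots into its bands, let $K\langle J\rangle$ be the result of infecting $K\#-K$ by $J$ along $\gamma$ and by $-J$ along $\tau\gamma$. Part (3) of the next lemma is a cancellation of the kind used by Cochran and Davis \cite{CD}.

\begin{lemma}\label{lem:sym}
\leavevmode
\begin{enumerate}
\item $K\langle J\rangle$ is isotopic to $-K\langle J\rangle$.
\item Let $a$ and $a'$ be the classes of lifts of $\alpha$ and $\tau\alpha$. In a quotient of the Alexander module on which $t=-1$, the classes of lifts of $\gamma$ and $\tau\gamma$ are $a+a'$ and $a-a'$, up to sign and order.
\item Suppose that a saddle move or a crossing change in the second summand lets us pull the knot out of the disks bounded by $\tau\alpha$, $\tau\alpha'$, and $\tau\alpha''$. After this move, the two infections amount to tying $J\#-J$ into the band encircled by $\alpha$.
\end{enumerate}
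\end{lemma}

\begin{proof}
(1) The map $\tau$ reverses the orientations of $S^3$ and of the knot, and it exchanges the infections.

(2) Near the origin, $\tau$ rotates a meridian by a half turn. So it has a lift $\tilde\tau$ to the infinite cyclic cover with $\tilde\tau^2=t$. We may take $a'=\tilde\tau a$. A lift of $\gamma$ has class $t^ja+t^ka'$, and its image under $\tilde\tau$ is $t^{k+1}a+t^ja'$.

(3) Use the freed disks to shrink $\gamma$ and $\tau\gamma$ to $\alpha'$ and $\alpha''$. These are coherently oriented parallels of $\alpha$.
\end{proof}

Now let $S=R$. Let $\theta$ be an unknotted band sum of $\alpha$ and $\beta$, and put $Q(J):=R(\theta,J)$. The class of $\theta$ generates $A(R)\cong\Lambda/(\lambda)$. Hence its Blanchfield self-pairing is $u/\lambda$ for some $u\in\Lambda$ with $u(2)\ne0$. For $m>0$ define
\[
J(m):=Q^{n-1}(mJ_1),\qquad K(m):=R(J(m),D),\qquad L(m):=K(m)\langle J(m)\rangle .
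\]
By (F1) and (F2), $J(m)$ is $(n-1)$-negative and $\nu^+$-trivial. The knot $L(m)$ is obtained from $R(U,D)\#-R(U,D)$ by infecting $\alpha$ and $\gamma$ by $J(m)$, and $\tau\alpha$ and $\tau\gamma$ by $-J(m)$.

\begin{lemma}\label{lem:inT}
The knots $K(m)$ and $L(m)$ lie in $\cT_n$.
\end{lemma}

\begin{proof}
View $K(m)$ as an infection of the slice knot $R(U,D)$, and as an infection of the slice knot $R(J(m),U)$. By (F1), it is $n$-negative, $n$-positive, and topologically slice.

Let $L'$ be $L(m)$ with the infection by $-D$ along $\tau\beta$ omitted. Cut the band of $L'$ encircled by $\tau\alpha$. By Lemma~\ref{lem:sym}~(3), we get the split union of an unknot and $R(J(m)\#J(m)\#-J(m),D)$. So $L'$ is concordant to $K(m)$. By (F1), $L(m)=L'(\tau\beta,-D)$ is topologically slice and $n$-negative. By Lemma~\ref{lem:sym}~(1), it is also $n$-positive.
\end{proof}

\subsection{Von Neumann $\rho$-invariants}

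The following lemma uses the method of Cochran, Harvey, and Leidy \cite{CHL09,CHL11}, adapted to negatons as in \cite{CK}. Let $O$ be the set of units of the local ring $\Z_{(3)}\subset\Q$.

\begin{lemma}\label{lem:rho}
Let $\eta_1,\ldots,\eta_k$ be an unlink of infection curves for a knot $S$. There is an integer $N>0$ with the following property. Let $K$ be obtained by infecting each $\eta_i$ by $\epsilon_iJ(m_i)$, where $\epsilon_i=\pm1$. Let $W$ be an $(n+1)$-negaton for $K$. Let
\[
x\colon A(K)\to\Lambda/(t-2)=\Q
\]
be a $\Lambda$-homomorphism with $x(P(W))=0$ and $x(\eta_i)\in\Z_{(3)}$ for all $i$. Then
\[
\Big|\sum_{x(\eta_i)\in O}\epsilon_im_i\Big|<N .
\]
\end{lemma}

\begin{proof}
Attach to $W$ the standard cobordisms \cite[Section~2]{CHL09} which undo the infections. We obtain a 4-manifold $X$ whose boundary consists of $M(S)$, copies $M_{i,1},\ldots,M_{i,n-1}$ of $\epsilon_iM(R)$, and $M_{i,n}=\epsilon_iM(m_iJ_1)$, for $1\le i\le k$. Up to homotopy, $X$ is $W$ with solid tori attached so as to kill the longitudes of the companions. Thus $X$ and $W$ have the same first homology, Alexander module, and Euler characteristic $b:=b_2(W)$.

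Let $\pi=\pi_1(X)$, and let $\mu_{i,j}$ be a meridian in $M_{i,j}$. Then $\mu_{i,1}$ is conjugate to $\eta_i$, and $\mu_{i,j+1}$ is conjugate to $\theta\subset M_{i,j}$. By induction, $\pi_1(M_{i,j})$ maps into $\pi^{(j)}$.

\medskip
(1) \emph{A normal series.} Embed $\Q=\Lambda/(t-2)$ in the injective $\Lambda$-module $\cI:=\Lambda[(t-2)^{-1}]/\Lambda$. Since $x(P(W))=0$, the map $x$ extends to $H_1(X;\Lambda)\to\cI$. Let $\cP^1:=\pi^{(1)}$, and let $B\subset\cI$ be its image. This is a finitely generated $\Z[t^{\pm1}]$-module killed by a power of $t-2$, hence a finitely generated $\Z[\frac12]$-module.

Suppose $n=1$. Compose a $\Q$-linear retraction $\cI\to\Q$ with the projection to $\Q/3\Z_{(3)}$, and call the result $\chi$. Let $B_0$ consist of the $h\in B$ with $\chi(t^jh)=0$ for all $j$, and let $\cP^2$ be its preimage in $\cP^1$. Then $\cP^1/\cP^2$ is a finite abelian $3$-group. In it, $\mu_{i,1}$ has order $3$ if $x(\eta_i)\in O$ and is trivial otherwise.

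Suppose $n\ge2$. Let $\cP^2:=\Ker\{\cP^1\to B\}$. Let $\Xi\subset\Q[B]$ be the multiplicative set generated by the elements $\lambda(h)$ with $h\in B\smallsetminus O$. It is invariant under $t$. Define normal subgroups
\begin{align*}
\cP^3&:=\Ker\{\cP^2\to\Xi^{-1}H_1(\cP^2;\Q)\},\\
\cP^{j+1}&:=\Ker\{\cP^j\to H_1(\cP^j;\Q)\}\quad(j\ge3).
\end{align*}
All the quotients $\cP^j/\cP^{j+1}$ are torsion-free abelian. In both cases $\pi^{(j)}\subset\cP^j$.

\medskip
(2) \emph{If $n\ge2$ and $x(\eta_i)\notin O$, then $\mu_{i,n}\in\cP^{n+1}$.} The class of $\theta\subset M_{i,1}$ in $H_1(\cP^2;\Q)$ is annihilated by $\lambda(h)\in\Xi$, where $h\in B$ is the image of $\mu_{i,1}$. So $\mu_{i,2}\in\cP^3$. Inductively, $\mu_{i,j}\in\cP^{j+1}$ for $j\ge2$.

\medskip
(3) \emph{If $n\ge2$ and $x(\eta_i)\in O$, then $\mu_{i,j}\notin\cP^{j+1}$ for all $j\le n$.} This is clear for $j=1$. Assume it for some $j<n$, and suppose that $\mu_{i,j+1}\in\cP^{j+2}$. Put $\Gamma=\pi/\cP^{j+1}$ and $H=\cP^j/\cP^{j+1}$. The coefficient system on $M_{i,j}$ is abelian and sends the meridian to some $g\ne1$ in $H$. By our supposition, $s\theta=0$ in $H_1(X;\Q\Gamma)$, where $s\in\Xi$ if $j=1$ and $s=1$ otherwise.

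Let $\cK$ be the skew field of fractions of $\Q\Gamma$. A connected finite complex with first Betti number one and a nontrivial map to $\Gamma$ has $H_0=H_1=0$ over $\cK$ \cite[Propositions~2.9 and~2.11]{COT03}. This applies to $X$. It also shows that each boundary component with nontrivial coefficient system is acyclic. If there are $c$ other boundary components, duality gives $\dim H_3(X;\cK)=c$, and so $\dim H_2(X;\cK)=b+c$. Moreover $H_2(\partial X;\cK)=\cK^c$ injects into $H_2(X;\cK)$. The $b$ surfaces in $W$ lift to the $\Gamma$-cover, with intersection matrix minus the identity. Hence their orthogonal complement in $H_2(X;\cK)$ is $H_2(\partial X;\cK)$.

Choose a 2-chain $F$ in $X$ over $\Q\Gamma$ with $\partial F=s\theta$. After adding multiples of the surfaces, we may assume that it is orthogonal to them. Choose a 2-chain $F_0$ in $M_{i,j}$ over $\cK$ with the same boundary. Then the class of $F-F_0$ comes from boundary components other than $M_{i,j}$, so its intersection with $F$ is zero. Modulo $\Q\Gamma$ and up to sign, this intersection is the Blanchfield self-pairing $s\bar s\,u(g)/\lambda(g)$ of $s\theta$. As $\Q\Gamma$ is free over $\Q[H]$, it follows that $\lambda(g)$ divides $s\bar s\,u(g)$ in $\Q[H]$.

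The group $H$ is countable and torsion-free abelian, so it embeds in the multiplicative group $\R_{>0}$ with $g\mapsto2$. The induced map $\Q[H]\to\R$ kills $\lambda(h)$ only for $h=g^{\pm1}$. When $j=1$, these two elements lie in $O$. So the map kills $\lambda(g)$ but not $s\bar s\,u(g)$, a contradiction.

\medskip
(4) \emph{Signatures.} Let $\phi\colon\pi\to\pi/\cP^{n+1}$ be the projection. Its target has a normal series whose factors are torsion-free abelian groups or abelian $3$-groups. For such a group, the second $L^2$-Betti number of $W$ is at most $\dim H_2(W;\Z_3)=b$; see \cite[Section~6]{CO} and \cite[Section~3]{Cha14}. The surfaces in $W$ span a negative definite submodule of dimension $b$. So the $L^2$-signature and the signature of $W$ both equal $-b$, and $\rho(M(K),\phi)=0$. Additivity under infection \cite[Proposition~3.2]{COT04}, \cite[Lemma~2.3]{CHL09} gives
\[
0=\rho(M(S),\phi)+\sum_{i,j}\rho(M_{i,j},\phi).
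\]
On $M_{i,n}$ the map $\phi$ is abelian. By (1)--(3), $\rho(M_{i,n},\phi)$ equals $\epsilon_im_i\rho_0$ if $x(\eta_i)\in O$ and is zero otherwise. Here $\rho_0$ is the average of $\sigma_{J_1}$ over the cube roots of unity if $n=1$, and over the circle if $n\ge2$ \cite{COT04,CO}. By (F2), $\rho_0\ne0$. The remaining terms are bounded by constants depending only on $M(S)$ and $M(R)$, by Cheeger and Gromov \cite{ChG}. The lemma follows.
\end{proof}

\subsection{The summand}

\begin{proposition}\label{prop:nonzero}
There is an integer $N>0$ such that, for all distinct positive multiples $m$ and $m'$ of $N$, each of the knots
\[
K(m)\#K(m),\qquad K(m)\#\pm K(m'),\qquad L(m)\#L(m')
\]
has $\|\cdot\|_{n+1}\ne0$.
\end{proposition}

\begin{proof}
Let $K$ be one of these knots. Then $K\#-K$ is obtained from a sum $S$ of copies of $\pm R(U,D)$ by infections as in Lemma~\ref{lem:rho}. Only finitely many pairs $(S,\{\eta_i\})$ occur, so one $N$ serves for all of them.

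Suppose $\|K\|_{n+1}=0$. Then there is an $(n+1)$-negaton $W$ for $K\#-K$ such that $I:=P(W)\cap A(K)$ is a metabolizer of $A(K)$. By \eqref{eq:proj}, $P(W)$ projects onto $I$. Let $A^+$ be the $(t-2)$-primary part of $A(K)$. The element $t$ acts on it as $2$, and the copies of $\alpha$ and $\tau\alpha$ give a basis.

\medskip
\noindent{\bf Case 1: $A^+\not\subset I$.} Choose a nonzero homomorphism $x\colon A(K)\to\Lambda/(t-2)$ with $x(I)=0$, and extend it by zero on $A(-K)$. Then $x(P(W))=0$. Rescale $x$ so that its values on the above basis lie in $\Z_{(3)}$ and at least one is a unit.

We compute the sum in Lemma~\ref{lem:rho}. A summand $\pm K(m)$ contributes $\pm m$ if $x$ is nonzero modulo $3$ on it, and $0$ otherwise. For a summand $L(m)$, note that $2\equiv-1\pmod3$. By Lemma~\ref{lem:sym}~(2), the curves $\alpha,\gamma,\tau\alpha,\tau\gamma$ span the four lines of $\Z_3^2$. Their weights are $m,m,-m,-m$. If $x$ is nonzero modulo $3$ on this summand, it kills exactly one line, and the contribution is $\pm m$. Otherwise the contribution is $0$.

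In every case the total is a nonzero multiple of $N$. This contradicts Lemma~\ref{lem:rho}.

\medskip
\noindent{\bf Case 2: $A^+\subset I$.} Consider the curve $\alpha$ in the first copy of $R(U,D)$. Some positive multiple $c\alpha$ vanishes in $H_1(W;\Z[t^{\pm1}])$. Let $r>c$ be an odd prime. Every prime factor of $2^r-1$ exceeds $r$, so $2^r-1$ is coprime to $c$. Hence the class $z$ of a lift of $\alpha$ lies in $P_r(W)$. The other summands of $S$ are slice, so their correction terms at $\fs_0$ vanish. By Lemma~\ref{lem:d}, (F3), and (F4),
\[
0\le d_{K\#-K}(2^{r-1}z)=d_S(2^{r-1}z)=d_{R(U,D)}(2^{r-1}z)\le-\tfrac32,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $n\ge1$]
Let $\Phi\colon\cC\to\bigoplus G_a$ be given by Theorem~\ref{thm:factor} for $(n+1)$-negatons. It vanishes on $\cB_{n+1}$. It also vanishes on knots with Alexander polynomial coprime to $\lambda$, since these have $A(K)=0$. Put $K_i:=K(iN)$ and $L_i:=L(iN)$.

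Since $\dim A(K_i)=2$ and all $w_a\ge2$, the element $\Phi(K_i)$ is zero or generates a single summand $G_a$. By Proposition~\ref{prop:nonzero}, $2\Phi(K_i)\ne0$ and $\Phi(K_i)\ne\pm\Phi(K_j)$ for $i\ne j$. So the $\Phi(K_i)$ generate distinct summands $G_a=\Z$.

By Lemma~\ref{lem:sym}~(1), $2L_i=0$ in $\cC$. By Proposition~\ref{prop:nonzero}, the $\Phi(L_i)$ are distinct elements of the torsion subgroup of $\bigoplus G_a$, which is a vector space over $\Z_2$. Pass to an infinite subsequence on which they are linearly independent.

Let $\cS_n$ be generated by the $K_i$ and these $L_i$. It lies in $\cT_n$ by Lemma~\ref{lem:inT}. The map $\Phi$ takes it isomorphically onto a direct summand $\Z^\infty\oplus\Z_2^\infty$ of $\bigoplus G_a$. Projecting onto this summand and applying the inverse isomorphism gives the retraction.
\end{proof}

\appendix
\section*{Appendix: double branched covers and the case $n=0$}
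\setcounter{theorem}{0}
\setcounter{equation}{0}
\renewcommand{\thetheorem}{A.\arabic{theorem}}
\renewcommand{\theequation}{A.\arabic{equation}}

Here $r=2$ and $H(K):=H_1(\Sigma_2(K))$, a group of odd order. Define $\|K\|'$ in the same way as $\|K\|_1$, with $A(K)$, $P(W)$, and dimension replaced by $H(K)$, $P_2(W)$, and the length of a finite abelian group.

\begin{theorem}\label{thm:finite}
There are groups $G_a\in\{\Z,\Z_2\}$, positive integers $w_a$, and a homomorphism $\Phi'=(\phi'_a)\colon\cC\to\bigoplus G_a$ vanishing on $\cB_1$, such that $\|K\|'=\sum w_a|\phi'_a(K)|$. No $\phi'_a$ is nonzero on two knots with coprime determinants.
\end{theorem}

\begin{proof}
Make the same replacements in Section~\ref{sec:factor}. The subgroups $P_2(W)$ are metabolizers by Lemma~\ref{lem:d}. Lemma~\ref{lem:glue} holds because pushouts commute with reduction modulo $t^2-1$. In the proof of Proposition~\ref{prop:match}, every subgroup serves as its own reduction, so Lemma~\ref{lem:red} is not needed. The rest is unchanged, except that $w_a$ need not be even. The last assertion holds because equivalent molecules are isomorphic groups.
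\end{proof}

For $z\in H(K)$ of prime power order, let $\sigma(K,z)$ be the Casson--Gordon signature \cite{CG} of the character $\lk(z,\cdot)$. It is an even function of $z$, is additive under connected sum, and changes sign under $K\mapsto-K$. Infection by $J$ along $\eta$ adds $2\sigma_J(\exp(2\pi\sqrt{-1}\lk(z,\tilde\eta)))$, where $\tilde\eta$ is a lift of $\eta$ \cite{Lit}.

\begin{lemma}\label{lem:finite}
If $\Phi'(K)=0$, then $H(K)$ has a metabolizer $I$ such that $d_K(z)\ge d_K(0)$ for all $z\in I$, and $\sigma(K,z)\ge\sigma(K,0)$ for all $z\in I$ of prime power order.
\end{lemma}

\begin{proof}
There is a $1$-negaton $W$ for $K\#-K$ such that $I:=P_2(W)\cap H(K)$ is a metabolizer. Lemma~\ref{lem:d}, applied to $(z,0)$, gives the first inequality.

If $z$ has $p$-power order, the character of $(z,0)$ extends, with $p$-power order, over the double cover $W_2$ of $W$. The infinite cyclic cover of $W$ has finite $H_1(\,\cdot\,;\Z_p)$. As in \cite[Lemma~4]{CG}, the twisted first homology of $W_2$ over $\C(t)$ is therefore zero. By duality and the Euler characteristic, the twisted second homology has dimension $2b_2(W)$. Hence the twisted signature is at least $-2b_2(W)=\operatorname{sign}(W_2)$. Their difference is $\sigma(K,z)-\sigma(K,0)$.
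\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $n=0$]
Let $p=4k+1$ be a sufficiently large prime, and put $S_C:=D_+(C,k)$ for $C\in\{U,D\}$. Then $S_D=S_U(\alpha,D)$, where $\alpha$ encircles the twisted band next to the clasp.

\medskip
(1) \emph{The knots $S_C$ are $0$-bipolar.} Changing a clasp crossing shows that $S_C$ is $0$-positive \cite[Proposition~3.1]{CHH}. By blowing up, a knot is $0$-negative if it can be unknotted by left-handed full twists along circles having linking number zero with it. A left-handed twist on two coherently oriented strands undoes the clasp of $D$ and lowers framings by $4$. So one such move turns $S_D$ into $D_+(U,k-4)$. Further twists on the band give the unknot, and they also unknot $S_U$. A similar argument appears in \cite{Chen}.

\medskip
(2) \emph{Their correction terms.} By \cite{AK}, $\Sigma_2(S_C)$ is $p/2$-surgery on the sum of $C$ and its reverse. A lift of $\alpha$ generates $H(S_C)=\Z_p$. With the usual labels $0\le i<p$, the Ni--Wu formula \cite[Proposition~1.6]{NW} gives the correction terms
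\[
\frac{(2i-p-1)^2}{8p}-\frac{1+(-1)^i}{4}-2\max\{V_{\lfloor i/2\rfloor},V_{\lceil(p-i)/2\rceil}\}.
\]
The label of $\fs_0$ is $(p+1)/2$. For $C=U$ all the $V_j$ vanish. For $C=D$ the surgery knot has genus $2$ and Ozsv\'ath--Szab\'o $\tau$-invariant $2$ \cite{Hed}. So $1\le V_0\le2$, $0\le V_1\le V_0$, and $V_j=0$ for $j\ge2$.

Write $d_C$ for $d_{S_C}$. The maximum of $d_U$ is attained exactly at $i=0,1$, and it tends to infinity with $p$. For large $p$ we conclude that
\begin{equation}\label{eq:values}
d_C(0)=0,\qquad\min d_D=\min d_U\ge-\tfrac12,\qquad1<\max d_D<\max d_U .
\end{equation}

\medskip
(3) \emph{Elements of infinite order.} Put $K_p:=S_D\#-S_U$, which lies in $\cT_0$. Since $H(S_C)=\Z_p$, we have $\|S_C\|'=1$. So $g_C:=\Phi'(S_C)$ generates a single summand $G_a$. A metabolizer of a sum of two forms on $\Z_p$ is the graph of a bijection $f$.

If $g_D=g_U$, then Lemma~\ref{lem:finite} for $K_p$ gives $d_D(z)\ge d_U(f(z))$ for all $z$. If $g_D=-g_C$ for some $C\in\{U,D\}$, the lemma for $-S_D\#-S_C$ gives $d_D(z)+d_C(f(z))\le0$ for all $z$. Both contradict \eqref{eq:values}. Hence $\Phi'(K_p)$ has coordinate $\pm1$ in a summand $G_a=\Z$.

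\medskip
(4) \emph{Elements of order two.} Let $J:=2J_1\#-J_2$. By (F2), $J$ is $\nu^+$-trivial, and for large $p$ the function $\sigma_J$ takes both signs on the $p$th roots of unity. Put
\[
L_C:=S_C\langle J\rangle,\qquad L_p:=L_D\#L_U .
\]
Change a negative clasp crossing in the second summand of $L_C$. By Lemma~\ref{lem:sym}~(3), the result is $D_+(C\#J\#-J,k)$, which is concordant to $S_C$. So $L_C$ is $0$-negative, and by Lemma~\ref{lem:sym}~(1) it is $0$-bipolar. Since $L_D$ is topologically concordant to $L_U$, we have $L_p\in\cT_0$. Also $2L_p=0$ in $\cC$.

Suppose $\Phi'(L_p)=0$, and let $I\subset H(L_D)\oplus H(L_U)$ be given by Lemma~\ref{lem:finite}. The isotropic lines in $H(L_D)=\Z_p^2$ are spanned by $a\pm a'$. On them, the Casson--Gordon signatures of $S_D$ and $-S_D$ cancel. By Lemma~\ref{lem:sym}~(2), a nonzero element of such a line links exactly one of the lifts of $\gamma$ and $\tau\gamma$ nontrivially. Hence $\sigma(L_D,z)-\sigma(L_D,0)$ takes both signs on each isotropic line. It follows that $I\cap H(L_D)=0$, so $I$ projects onto $H(L_U)$.

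By (F3), $d_{L_C}(z,z')=d_C(z)-d_C(z')$. Its extreme values are $\pm o_C$, where $o_C:=\max d_C-\min d_C$. Choose an element of $I$ whose second coordinate minimizes $d_{L_U}$. Lemma~\ref{lem:finite} gives $o_D-o_U\ge0$, contrary to \eqref{eq:values}. Thus $\Phi'(L_p)$ has order two.

\medskip
The determinants of $K_p$ and $L_p$ are powers of $p$. By Theorem~\ref{thm:finite}, different primes involve disjoint sets of summands $G_a$. Let $\cS_0$ be generated by all the $K_p$ and $L_p$. By (3) and (4), $\Phi'$ maps $\cS_0$ isomorphically onto a direct summand $\Z^\infty\oplus\Z_2^\infty$ of $\bigoplus G_a$. Since $\Phi'$ vanishes on $\cB_1$ and on knots of determinant one, the resulting retraction vanishes on $\cB_1+\Delta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} S.~Akbulut and R.~Kirby, \emph{Branched covers of surfaces in 4-manifolds}, Math. Ann. \textbf{252} (1980).

\bibitem{CG} A.~Casson and C.~Gordon, \emph{Cobordism of classical knots}, \`A la recherche de la topologie perdue, Birkh\"auser, 1986.

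\bibitem{Cha14} J.~C. Cha, \emph{Amenable $L^2$-theoretic methods and knot concordance}, Int. Math. Res. Not. (2014).

\bibitem{Cha21} J.~C. Cha, \emph{Primary decomposition in the smooth concordance group of topologically slice knots}, Forum Math. Sigma \textbf{9} (2021).

\bibitem{CK} J.~C. Cha and M.~H. Kim, \emph{The bipolar filtration of topologically slice knots}, Adv. Math. \textbf{388} (2021).

\bibitem{CO} J.~C. Cha and K.~Orr, \emph{$L^2$-signatures, homology localization, and amenable groups}, Comm. Pure Appl. Math. \textbf{65} (2012).

\bibitem{ChG} J.~Cheeger and M.~Gromov, \emph{Bounds on the von Neumann dimension of $L^2$-cohomology and the Gauss--Bonnet theorem for open manifolds}, J. Differential Geom. \textbf{21} (1985).

\bibitem{Chen} W.~Chen, \emph{A note on 0-bipolar knots of concordance order two}, arXiv:1712.09622.

\bibitem{CD} T.~Cochran and C.~Davis, \emph{Counterexamples to Kauffman's conjectures on slice knots}, Adv. Math. \textbf{274} (2015).

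\bibitem{CHH} T.~Cochran, S.~Harvey, and P.~Horn, \emph{Filtering smooth concordance classes of topologically slice knots}, Geom. Topol. \textbf{17} (2013).

\bibitem{CHL09} T.~Cochran, S.~Harvey, and C.~Leidy, \emph{Knot concordance and higher-order Blanchfield duality}, Geom. Topol. \textbf{13} (2009).

\bibitem{CHL11} T.~Cochran, S.~Harvey, and C.~Leidy, \emph{Primary decomposition and the fractal nature of knot concordance}, Math. Ann. \textbf{351} (2011).

\bibitem{CH} T.~Cochran and P.~Horn, \emph{Structure in the bipolar filtration of topologically slice knots}, Algebr. Geom. Topol. \textbf{15} (2015).

\bibitem{COT03} T.~Cochran, K.~Orr, and P.~Teichner, \emph{Knot concordance, Whitney towers and $L^2$-signatures}, Ann. of Math. \textbf{157} (2003).

\bibitem{COT04} T.~Cochran, K.~Orr, and P.~Teichner, \emph{Structure in the classical knot concordance group}, Comment. Math. Helv. \textbf{79} (2004).

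\bibitem{DHST} I.~Dai, J.~Hom, M.~Stoffregen, and L.~Truong, \emph{More concordance homomorphisms from knot Floer homology}, Geom. Topol. \textbf{25} (2021).

\bibitem{Don} S.~Donaldson, \emph{An application of gauge theory to four-dimensional topology}, J. Differential Geom. \textbf{18} (1983).

\bibitem{Endo} H.~Endo, \emph{Linear independence of topologically slice knots in the smooth cobordism group}, Topology Appl. \textbf{63} (1995).

\bibitem{Fre} M.~Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem{GS} F.~Gonz\'alez-Acu\~na and H.~Short, \emph{Cyclic branched coverings of knots and homology spheres}, Rev. Mat. Univ. Complut. Madrid \textbf{4} (1991).

\bibitem{GRS} J.~E. Grigsby, D.~Ruberman, and S.~Strle, \emph{Knot concordance and Heegaard Floer homology invariants in branched covers}, Geom. Topol. \textbf{12} (2008).

\bibitem{Hed} M.~Hedden, \emph{Knot Floer homology of Whitehead doubles}, Geom. Topol. \textbf{11} (2007).

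\bibitem{HKL} M.~Hedden, S.-G. Kim, and C.~Livingston, \emph{Topologically slice knots of smooth concordance order two}, J. Differential Geom. \textbf{102} (2016).

\bibitem{HLR} M.~Hedden, C.~Livingston, and D.~Ruberman, \emph{Topologically slice knots with nontrivial Alexander polynomial}, Adv. Math. \textbf{231} (2012).

\bibitem{Hom} J.~Hom, \emph{An infinite-rank summand of topologically slice knots}, Geom. Topol. \textbf{19} (2015).

\bibitem{JN} S.~Jabuka and S.~Naik, \emph{Order in the concordance group and Heegaard Floer homology}, Geom. Topol. \textbf{11} (2007).

\bibitem{KPT} S.~Kang, J.~Park, and M.~Taniguchi, \emph{$\widetilde H$-cobordisms, infinite cyclic covers, and real Seiberg--Witten theory}, arXiv:2609.18043.

\bibitem{KKK} M.~H. Kim, S.-G. Kim, and T.~Kim, \emph{One-bipolar topologically slice knots and primary decomposition}, arXiv:1911.08055.

\bibitem{KP} M.~H. Kim and K.~Park, \emph{An infinite-rank summand of knots with trivial Alexander polynomial}, J. Symplectic Geom. \textbf{16} (2018).

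\bibitem{Lit} R.~Litherland, \emph{Cobordism of satellite knots}, Contemp. Math. \textbf{35} (1984).

\bibitem{LN} C.~Livingston and S.~Naik, \emph{Obstructing four-torsion in the classical knot concordance group}, J. Differential Geom. \textbf{51} (1999).

\bibitem{NW} Y.~Ni and Z.~Wu, \emph{Cosmetic surgeries on knots in $S^3$}, J. Reine Angew. Math. \textbf{706} (2015).

\bibitem{OSS} P.~Ozsv\'ath, A.~Stipsicz, and Z.~Szab\'o, \emph{Concordance homomorphisms from knot Floer homology}, Adv. Math. \textbf{315} (2017).

\bibitem{OS} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary}, Adv. Math. \textbf{173} (2003).

\bibitem{Ril} R.~Riley, \emph{Growth of order of homology of cyclic branched covers of knots}, Bull. London Math. Soc. \textbf{22} (1990).

\bibitem{Sato} K.~Sato, \emph{A full-twist inequality for the $\nu^+$-invariant}, Topology Appl. \textbf{245} (2018).

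\end{thebibliography}

\end{document}
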